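\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\Sp}{\mathbb S_+}
\newcommand{\PP}{\mathtt P}
\newcommand{\one}{\mathbf 1}
\newcommand{\head}[1]{\bigskip\noindent\textit{#1}\ }
\newcommand{\subhead}[1]{\bigskip\noindent\textbf{#1}\ }

\title{A Short Proof of Random Field Induced Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Crawford's theorem that the classical O$(n)$ model, in a weak random field confined to a hyperplane, orders perpendicular to that hyperplane at low temperature. The spins are folded into a hemisphere. One weighted energy inequality shows that ground states of the folded model stay near the pole on average, the maximum principle keeps them off the equator, and comparison with independent percolation recovers the signs. The argument works in every dimension $d\ge2$, for every $n\geq 2$, and for every boundary field with a positive perpendicular component. It also shows that order persists at every strength of the Gaussian field.
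\end{abstract}

\head{Introduction.}
Quenched disorder usually works against long range order. A random field removes the transition of the two-dimensional Ising model \cite{IM,AW}, and the two-dimensional XY model has no magnetization even without disorder \cite{MW}. Yet a random field acting along one axis makes the XY model magnetize along the other. This effect is called random field induced order.

We use the model of Crawford's letter \cite{Cr}. Let $d,n\ge2$ and $\Lambda_N=\{-N/2,\dots,N/2-1\}^d$, and let $\partial\Lambda_N$ be the set of sites of $\Lambda_N$ with a neighbor outside it. Spins $\sigma_x\in\mathbb S^{n-1}$ have the Hamiltonian
\begin{equation}\label{E:H}
\HH_N(\sigma)=\sum_{\langle xy\rangle\subset\Lambda_N}|\sigma_x-\sigma_y|^2-\epsilon\sum_{x\in\Lambda_N}\alpha_x\cdot\sigma_x-\sum_{x\in\partial\Lambda_N}u\cdot\sigma_x .
\end{equation}
The $\alpha_x$, $x\in\Z^d$, are independent standard Gaussian vectors in the hyperplane $e_n^\perp$, and $\PP$ is the orthogonal projection onto this hyperplane. We write $\langle\cdot\rangle_N^{\beta,u}$ for the Gibbs state with uniform a priori measure, and $\E$ for the average over $\alpha$. This is the RFO$(n;n-1)$ model.

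The effect was predicted by Aharony \cite{Ah}, and the two-dimensional case was then disputed \cite{DF,MP}; see also \cite{We}. Theorem~1 of \cite{Cr} asserts ordering along $e_n$ for $d=2,3$, and the letter sketches a proof. Our purpose is to prove that theorem in a few pages. We first describe the earlier work on which we draw.

\head{The Contour Proofs.}
Detailed proofs were given by Crawford for $d=3$ \cite{Cr3} and by Crawford and Ruszel for $d=2$ \cite{CR}. Both treat $n=2$, with boundary spins frozen along the ordering axis. They define contours using two length scales, classify regions by the regularity of the disorder, and modify the spins near a contour in several stages. From these works and \cite{Cr} we take the response field $g$ and the length $1/m$ defined below, and the insight that $|\nabla g|^2$ acts as a mass. We use none of their lemmas.

\head{Maps into a Hemisphere.}
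Folding a sphere onto a hemisphere does not increase Dirichlet energy, and a minimizer in a hemisphere either lies in the equator or avoids it. These facts, and the associated stability inequality, are familiar for harmonic maps \cite{SS,INSZ}. We prove the lattice versions we need. We combine them with two standard devices of elliptic theory: a Caccioppoli inequality with an exponential weight, and a corrector.

\head{Embedded Clusters.}
Given the folded spins, the signs of $\sigma_x\cdot e_n$ form an Ising ferromagnet. Its cluster representation \cite{ES} is Wolff's \cite{Wo}; see also \cite{CC}. Garban and de Montgolfier \cite{GM} studied the anisotropic Heisenberg model by controlling ground states in a box uniformly in the boundary condition, passing to low temperature, and comparing good boxes with site percolation. Our proof has the same outline.

\head{Main Results:}
On $\Z^d$ let $|\cdot|$ be the maximum norm. Put
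\[
Q=\{x\in\Z^d:|x|\le(2\epsilon)^{-1}\},\qquad M_z=\epsilon^d\sum_{x\in z+Q}\sigma_x,\qquad
\delta=\begin{cases}|\log\epsilon|^{-1}& d=2,\\ \epsilon& d\ge3.\end{cases}
\]
For $a\in(0,1/2]$ let $\UU_a=\{u\in\R^n: u\cdot e_n\ge a,\ |u|\le1/a\}$.

\begin{thm}\label{T:1}
Let $d,n\ge2$. There are $\epsilon_0>0$ and $C<\infty$, depending only on $d$ and $n$, with the following property. For every $\epsilon\in(0,\epsilon_0)$ and $a\in(0,1/2]$ there is $\beta_0(\epsilon,a)<\infty$ such that
\[
\liminf_{N\to\infty}\E\big[\langle M_z\cdot e_n\rangle_N^{\beta,u}\big]\ge1-C\delta
\]
for all $\beta>\beta_0$, $u\in\UU_a$ and $z\in\Z^d$.
\end{thm}

Taking $\xi(\epsilon)=a=C\delta$ gives Theorem~1 of \cite{Cr}. Any larger $\xi$, such as $|\log\epsilon|^{-1/2}$, serves as well. Theorem~\ref{T:1} also covers two cases left open there, namely $d\ge4$ and arbitrarily small $u\cdot e_n>0$. The same proof gives a second result, in which the field need not be weak.

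\begin{thm}\label{T:2}
Let $d,n\ge2$. For every $\epsilon>0$ and $a\in(0,1/2]$ there are $c>0$ and $\beta_1<\infty$ such that
\[
\liminf_{N\to\infty}\E\big[\langle\sigma_z\cdot e_n\rangle_N^{\beta,u}\big]\ge c
\]
for all $\beta>\beta_1$, $u\in\UU_a$ and $z\in\Z^d$.
\end{thm}

For earlier work on ground states in strong uniaxial fields, see Feldman \cite{Fe}.

Like the statement in \cite{Cr}, Theorem~\ref{T:1} asserts only that $\beta_0$ is finite. We obtain $\beta_0$ by compactness and do not estimate it. In the cases they treat, the contour proofs give the further information that $\beta_0$ is at most of order $\epsilon^{-2}$, up to logarithms.

\head{Extensions:}
The proofs are unchanged if $u$ is replaced by deterministic vectors $u_x\in\UU_a$ that vary along $\partial\Lambda_N$. This includes the frozen boundary spins of \cite{Cr3,CR}. For Theorem~\ref{T:1}, the $\alpha_x$ may be any i.i.d.\ vectors with mean zero, covariance $\PP$ and a finite fourth moment, on which the constants then depend. The one extra term this produces is estimated after Lemma~\ref{L:moments}.

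\head{Proofs.}
Let $\Sp=\{v\in\mathbb S^{n-1}:v\cdot e_n\ge0\}$. Configurations with values in $\Sp$ are denoted by $\tau$, and $t_x=\tau_x\cdot e_n\in[0,1]$ is the \emph{height} at $x$. Lemmas~\ref{L:moments}--\ref{L:boxes} control the heights of energy minimizers, and Lemmas~\ref{L:laplace}--\ref{L:perc} pass to positive temperature.

Constants $C$ depend only on $d$ and $n$. We write $\nabla_if_x=f_{x+\hat\imath}-f_x$, where $\hat\imath$ is the $i$th lattice unit vector, $|\nabla f_x|^2=\sum_i|\nabla_if_x|^2$, and $\Delta f_x=\sum_{y\sim x}(f_y-f_x)$. Vectors and matrices carry the Euclidean inner product of their entries. The inner product and norm of $\ell^2(\Z^d)$ are $(\cdot,\cdot)$ and $\|\cdot\|$.

\subhead{Calculations for the Trial State.}
Let $\epsilon$ be small. Set $m^2=\epsilon^2|\log\epsilon|$ if $d=2$ and $m^2=\epsilon^2$ if $d\ge3$, so that $\epsilon\le m\le1$. The operator $G=(m^2-\Delta)^{-1}$ is convolution with a nonnegative summable kernel $G(x)$. Define the stationary fields
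\[
h=\frac{\epsilon\alpha}2,\qquad g=Gh,\qquad \rho=\frac{e_n+g}{\sqrt{1+|g|^2}},\qquad r=\rho-g .
\]
The unit vectors $\rho_x$ are our trial state. They satisfy $|\rho_x-e_n|\le|g_x|$. The $n-1$ components of $g$ are centered, independent and identically distributed, so the matrix
\[
A_x=\sum_i\nabla_ig_x\otimes\nabla_ig_x
\]
has mean $\kappa\PP$, where $\kappa=\E|\nabla g^1_0|^2$. Let $Y=A-\kappa\PP$ be its fluctuation and $\psi=GY$ the corresponding corrector. Every error term below will be bounded using the single stationary field
\[
Z_x=|\nabla r_x|^2+m^2|g_x|^2+|\nabla\psi_x|^2+m^2|\psi_x|^2 .
\]

\begin{lem}\label{L:moments}
For small $\epsilon$ we have $\kappa\ge m^2/C$ and $\E Z_0\le Cm^2\delta$.
\end{lem}

\begin{proof}
Let $D(k)=\sum_i(2-2\cos k_i)\asymp|k|^2$ and $I_j=\int(D+m^2)^{-j}$, where $\int$ is the normalized integral over $[-\pi,\pi]^d$. If $d=2$, then $I_1\asymp|\log m|$ and $I_2\le Cm^{-2}$. If $d\ge3$, then $I_1\asymp1$ and $I_2\le Cm^{-1}$. In both cases
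\[
\epsilon^2I_1\asymp m^2,\qquad \epsilon^2I_2\le C\delta .
\]
By Parseval's identity, $\E|g_0|^2=\frac{n-1}4\epsilon^2I_2\le C\delta$, and $\kappa=\frac14\epsilon^2(I_1-m^2I_2)\asymp m^2$ once $\delta$ is small.

The map $v\mapsto(e_n+v)/\sqrt{1+|v|^2}-v$ on $e_n^\perp$ has bounded second derivatives, and its first derivative vanishes at $0$. Hence $|\nabla_ir_0|\le C(|g_0|+|g_{\hat\imath}|)|\nabla_ig_0|$. By Cauchy--Schwarz and Gaussian fourth moments,
\[
\E|\nabla r_0|^2\le C\,\E|g_0|^2\,\E|\nabla g_0|^2\le Cm^2\delta .
\]

Finally, let $c_{ij}(x)=\E[\nabla_ig^1_x\,\nabla_jg^1_0]$. Wick's formula gives $\E[Y_x\cdot Y_0]=n(n-1)\sum_{i,j}c_{ij}(x)^2$, and Parseval's identity gives
\[
\sum_x\sum_{i,j}c_{ij}(x)^2=\frac{\epsilon^4}{16}\int\frac{D^2}{(D+m^2)^4}\le\epsilon^4I_2 .
\]
Using stationarity, $(m^2-\Delta)\psi=Y$ and $0\le G(x)\le I_1$, we obtain
\[
\E\big[|\nabla\psi_0|^2+m^2|\psi_0|^2\big]=\E[\psi_0\cdot Y_0]=\sum_xG(x)\,\E[Y_x\cdot Y_0]\le C\epsilon^4I_1I_2\le Cm^2\delta .\qedhere
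\]
\end{proof}

For non-Gaussian disorder as in the Extensions, the fourth moments of $g$ and $\nabla g$ are still bounded by a constant times the squared second moments. The covariance $\E[Y_x\cdot Y_0]$ gains a cumulant term of size at most $C\epsilon^4\sum_y|\nabla G(x-y)|^2|\nabla G(-y)|^2$. Its sum over $x$ is at most $C\epsilon^4I_1^2\le C\epsilon^4I_2$, so the lemma still holds.

\subhead{The Key Inequality.}
Call $\tau\in\Sp^{\Z^d}$ a \emph{ground state} if no change of finitely many spins, within $\Sp$, lowers the formal energy
\begin{equation}\label{E:formal}
\sum_{\langle xy\rangle}|\tau_x-\tau_y|^2-2\sum_xh_x\cdot\tau_x .
\end{equation}
We measure the distance from the pole by
\[
F(\tau)=\frac1{|Q|}\sum_{x\in Q}(1-t_x)\in[0,1].
\]

\begin{lem}\label{L:key}
For small $\epsilon$ there is a random variable $X$ with $\E X\le C\delta$ such that, almost surely, every ground state satisfies $F(\tau)\le X$.
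\end{lem}

\begin{proof}
Let $\phi_x=\exp(-\gamma\epsilon|x|)$. The number $\gamma\in(0,1]$ is chosen in Step~3, and until then the constants do not depend on it. For neighbors $x,y$,
\begin{equation}\label{E:phi}
|\phi_x-\phi_y|\le2\gamma m\min(\phi_x,\phi_y).
\end{equation}
Given a ground state $\tau$, put
\[
w=\tau-\rho,\qquad f=\phi w,\qquad U=\|\nabla f\|^2+m^2\|f\|^2,\qquad V=\sum_x\phi_x^2Z_x .
\]
We will show that $U\le CV$. Note that $|w|\le2$, so $U$ is finite. We work on the almost sure event that $\sum_x\phi_x^2(|h_x|+|A_x|+Z_x)<\infty$, which justifies the summations by parts below.

\smallskip
\emph{Step 1: minimality bounds the gradient.} We claim that
\begin{equation}\label{E:stab}
\|\nabla f\|^2+2(\Delta\tau+h,\phi f)\ge0 .
\end{equation}
By dominated convergence it suffices to prove this with $\phi$ set to zero outside a finite set. Since $\tau_x$ and $\rho_x$ are unit vectors, $2\tau_x\cdot w_x=|w_x|^2$. Therefore, for $s\in(0,1)$,
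\[
\hat\tau_x=\Big(\tau_x-s\phi_x^2w_x,\ \sqrt{s(1-s\phi_x^2)}\;\phi_xw_x\Big)
\]
is a unit vector of $\R^n\times\R^n$. Evaluate \eqref{E:formal} on such configurations using the field $(h,0)$. The energy of $\hat\tau$ minus that of $(\tau,0)$ equals $s$ times the left side of \eqref{E:stab}, plus $O(s^2)$.

Now apply at each site the folding map
\[
(v,v')\longmapsto\PP v+\sqrt{(v\cdot e_n)^2+|v'|^2}\;e_n .
\]
It is $1$-Lipschitz and preserves $\PP v$, so it does not raise the energy. It sends unit vectors into $\Sp$ and $(\tau_x,0)$ to $\tau_x$, so it turns $\hat\tau$ into a finite modification of $\tau$. As $\tau$ is a ground state, the energy difference above is nonnegative. Letting $s\downarrow0$ proves \eqref{E:stab}.

Since $\tau=w+r+g$, we have $\Delta\tau+h=\Delta w+\Delta r+m^2g$. On each edge,
\[
(w_y-w_x)\cdot(\phi_y^2w_y-\phi_x^2w_x)=|f_y-f_x|^2-(\phi_y-\phi_x)^2\,w_x\cdot w_y .
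\]
Summation by parts thus turns \eqref{E:stab} into
\[
\|\nabla f\|^2\le2\sum_{\langle xy\rangle}(\phi_y-\phi_x)^2\,w_x\cdot w_y-2\big(\nabla r,\nabla(\phi f)\big)+2m^2(\phi g,f).
\]
By \eqref{E:phi}, the first term is at most $C\gamma^2m^2\|f\|^2$, and $|\nabla(\phi f)_x|\le C\phi_x(|\nabla f_x|+m|f_x|)$. Cauchy--Schwarz gives
\begin{equation}\label{E:grad}
\|\nabla f\|^2\le C\gamma^2U+C\sqrt{UV}.
\end{equation}

\smallskip
\emph{Step 2: the unit length constraint produces a mass.} Let $y=x+\hat\imath$. Subtracting $(\rho_x+\rho_y)\cdot\nabla_i\rho_x=0$ from $(\tau_x+\tau_y)\cdot\nabla_i\tau_x=0$ gives
\[
2\,w_x\cdot\nabla_i\rho_x=-(\tau_x+\tau_y+\nabla_i\rho_x)\cdot\nabla_iw_x .
\]
The vector in parentheses has length at most $4$. Since $g=\rho-r$, it follows that
\[
|w_x\cdot\nabla_ig_x|\le2|\nabla_iw_x|+2|\nabla_ir_x| .
\]
Multiply by $\phi_x$, square, and sum over $x$ and $i$. By \eqref{E:phi} we have $\phi_x|\nabla_iw_x|\le|\nabla_if_x|+2\gamma m|f_y|$, so
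\begin{equation}\label{E:A}
(f,Af)\le C\big(\|\nabla f\|^2+\gamma^2U+V\big).
\end{equation}
Next we replace $A$ by its mean. From $|f|\le2\phi$ we get $|f_x\otimes f_x|\le2\phi_x|f_x|$ and $|\nabla(f\otimes f)_x|\le C\phi_x|\nabla f_x|$. As $Y=(m^2-\Delta)\psi$,
\begin{equation}\label{E:Y}
|(f,Yf)|=\big|\big(\nabla\psi,\nabla(f\otimes f)\big)+m^2(\psi,f\otimes f)\big|\le C\sqrt{UV}.
\end{equation}
Together, \eqref{E:A} and \eqref{E:Y} bound $\kappa\|\PP f\|^2=(f,Af)-(f,Yf)$.

On the hemisphere, $|\tau_x-e_n|^2=2(1-t_x)\le2(1-t_x^2)=2|\PP\tau_x|^2$. Combined with $|\rho_x-e_n|\le|g_x|$, this gives $|w_x|\le C(|\PP w_x|+|g_x|)$. Since $m^2\le C\kappa$ by Lemma~\ref{L:moments}, we conclude that
\begin{equation}\label{E:mass}
m^2\|f\|^2\le C\kappa\|\PP f\|^2+CV\le C\big(\|\nabla f\|^2+\gamma^2U+\sqrt{UV}+V\big).
\end{equation}

\smallskip
\emph{Step 3: absorption.} By \eqref{E:grad} and \eqref{E:mass}, $U\le C(\gamma^2U+\sqrt{UV}+V)$. Fix $\gamma=\gamma(d,n)$ so that $C\gamma^2\le1/2$. Then $U\le CV$.

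We have $1-t_x=\frac12|\tau_x-e_n|^2\le|w_x|^2+|g_x|^2$. Moreover $\phi^2\ge1/3$ on $Q$, and $\epsilon^d|Q|\ge(1-\epsilon)^d$. Hence
\[
F(\tau)\le C\epsilon^d\big(\|f\|^2+\|\phi g\|^2\big)\le C\epsilon^dm^{-2}V=:X .
\]
The variable $X$ does not depend on $\tau$. Since $\sum_x\phi_x^2\le C\epsilon^{-d}$, Lemma~\ref{L:moments} gives $\E X\le C\delta$.
\end{proof}

\subhead{Minimizers in Boxes.}
From now on $a\in(0,1/2]$ is fixed, and $\epsilon>0$ is arbitrary unless we say otherwise. A \emph{box} is a product of finite intervals of $\Z$. A field $b:B\to\R^n$ on a box $B$ is \emph{admissible} if
\[
b_x\cdot e_n\ge0\qquad\text{and}\qquad|b_x|\le a^{-1}\,\#\{y\notin B:y\sim x\}\qquad\text{for all }x\in B.
\]
For $\tau\in\Sp^B$ put
\[
\HH_B^b(\tau)=\sum_{\langle xy\rangle\subset B}|\tau_x-\tau_y|^2-\sum_{x\in B}(\epsilon\alpha_x+b_x)\cdot\tau_x .
\]
Let $\GG_B$ be the set of all $\tau$ that minimize $\HH^b_B$ over $\Sp^B$ for some admissible $b$. It depends on the disorder only through $\epsilon\alpha|_B$. The admissible fields form a compact set, so $\{(\alpha|_B,\tau):\tau\in\GG_B\}$ is closed. In particular $\GG_B$ is compact, and the maximum of a continuous function over $\GG_B$ is measurable in $\alpha$. We need two elementary facts.

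\smallskip
\emph{Restriction.} For $u\in\UU_a$, the Hamiltonian \eqref{E:H} has the form $\HH^b_{\Lambda_N}$ with $b$ admissible. Freezing the spins of $\tau\in\Sp^B$ outside a smaller box $B'$ turns $\HH_B^b$ into $\HH_{B'}^{b'}$ plus a constant, where $b'_x=b_x+2\sum_{y\in B\setminus B',\,y\sim x}\tau_y$. This field is admissible for $B'$ because $2\le1/a$. In particular, elements of $\GG_B$ restrict to elements of $\GG_{B'}$.

\smallskip
\emph{Maximum principle.} If $\tau\in\GG_B$ has positive height at one site, then it has positive height at every site. Indeed, $\tau_x$ maximizes $v\cdot\tau_x$ over $\Sp$, where $v=\epsilon\alpha_x+b_x+2\sum_{y\in B,\,y\sim x}\tau_y$. If a neighbor of $x$ has positive height, then $v\cdot e_n>0$, so $\tau_x=v/|v|$ has positive height too.

\smallskip
Call $B$ \emph{good} if every $\tau\in\GG_B$ has positive height at every site of $B$.

\begin{lem}\label{L:boxes}
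\textup{(a)} For small $\epsilon$ there is a box $B_0\supset Q$ such that $\bar F=\max_{\GG_{B_0}}F$ satisfies $\E\bar F\le C\delta<1$.

\textup{(b)} For every $\epsilon>0$, the probability that $B$ is good tends to $1$ as the shortest side of $B$ tends to infinity.
\end{lem}

\begin{proof}
(a) For $\Lambda_L\supset Q$ let $F_L=\max_{\GG_{\Lambda_L}}F$. By restriction, $F_L$ decreases in $L$. Choose a maximizer for each $L$ and pass to a subsequence that converges at every site. The limit is a ground state, since admissible fields vanish away from the boundary and the energy change of a finite modification is continuous. By Lemma~\ref{L:key}, $\lim_LF_L\le X$ almost surely. By bounded convergence, $\E F_L\le\E X+\delta$ for some $L$, and we take $B_0=\Lambda_L$.

(b) First let $\epsilon$ be small. By (a), $\bar F<1$ with positive probability. Hence the event
\[
\{\text{no element of $\GG_{B_0}$ has height identically zero}\}
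\]
has positive probability. Keep this $B_0$ and vary $\epsilon$. The Gaussian laws of $\epsilon\alpha|_{B_0}$ are mutually absolutely continuous, so the event has positive probability for every $\epsilon>0$.

A box $B$ with long sides contains many disjoint translates of $B_0$. By independence, the translated event occurs in one of them with probability tending to $1$. When it does, restriction shows that every $\tau\in\GG_B$ has positive height somewhere. By the maximum principle, $B$ is then good.
\end{proof}

\subhead{The Percolation Argument.}
Write $\sigma_x=\PP\tau_x+s_xt_xe_n$ with $\tau_x\in\Sp$ and $s_x=\pm1$. Add a vertex $*$ with $s_*=1$, and join it by an edge to each site of $\partial\Lambda_N$. The random field does not act on the signs, so
\[
\HH_N(\sigma)=\HH_N(\tau)+\sum_{xy}J_{xy}\one\{s_x\ne s_y\},\qquad J_{xy}=4t_xt_y,\quad J_{x*}=2(u\cdot e_n)t_x,
\]
where the sum runs over the edges of the enlarged graph.

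Let $p_{xy}=1-\exp(-\beta J_{xy})$. The Boltzmann factor of an edge is $(1-p_{xy})+p_{xy}\one\{s_x=s_y\}$. Expand the product over edges, and call an edge open if the second term is chosen. Summing over the signs gives the following joint law of $\tau$ and the set $\omega$ of open edges:
\begin{equation}\label{E:nu}
\nu(d\tau,\omega)\propto\exp(-\beta\HH_N(\tau))\,2^{k(\omega)}\,\mathbf P_\tau(\omega)\,d\tau .
\end{equation}
Here $d\tau$ is the uniform probability measure, $\mathbf P_\tau$ opens the edges independently with probabilities $p_{xy}$, and $k(\omega)$ counts the clusters not containing $*$. Given $(\tau,\omega)$, those clusters carry independent fair signs. Therefore
\begin{equation}\label{E:ES}
\langle\sigma_x\cdot e_n\rangle_N^{\beta,u}=\nu\big(t_x\one\{x\leftrightarrow*\}\big).
\end{equation}
Changing one edge changes $k$ by at most one, so
\begin{equation}\label{E:edge}
\nu(xy\text{ is closed}\mid\tau,\text{ all other edges})\le2\exp(-\beta J_{xy}).
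\end{equation}

For a box $B$, let $\mu_{B,\beta}^b$ be the probability measure on $\Sp^B$ proportional to $\exp(-\beta\HH_B^b)\,d\tau$. For a closed set $K\subset\Sp^B$ put
\[
q_\beta(B,K)=\min\Big\{1,\ 2^{(2d+1)|B|}\sup_{b\text{ admissible}}\mu^b_{B,\beta}(K)\Big\}.
\]
This number depends on the disorder only in $B$, and it does not depend on $N$ or $u$.

\begin{lem}\label{L:laplace}
If $B\subset\Lambda_N$ and $u\in\UU_a$, then $\nu(\tau|_B\in K\mid\tau|_{\Lambda_N\setminus B})\le q_\beta(B,K)$. If $K\cap\GG_B=\emptyset$, then $q_\beta(B,K)\to0$ as $\beta\to\infty$.
\end{lem}

\begin{proof}
By \eqref{E:nu} and restriction, the conditional law of $\tau|_B$ is proportional to $W(\tau)\,\mu^b_{B,\beta}$ for an admissible $b$, where $W(\tau)=\sum_\omega2^{k(\omega)}\mathbf P_\tau(\omega)$. If $\tau=\tau'$ outside $B$, then $\mathbf P_\tau$ and $\mathbf P_{\tau'}$ can be coupled to agree on all edges that do not touch $B$. At most $(2d+1)|B|$ edges touch $B$, so $W(\tau)\le2^{(2d+1)|B|}W(\tau')$. This proves the first claim.

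The excess energy $\HH^b_B(\tau)-\min\HH^b_B$ is continuous in $(b,\tau)$. If $K\cap\GG_B=\emptyset$, then by compactness the excess is at least some $2c>0$ for all $\tau\in K$ and all admissible $b$. It is Lipschitz in $\tau$, uniformly in $b$. So it is at most $c$ on a neighborhood of a minimizer whose measure is at least some $c'>0$, independent of $b$. Thus $\mu^b_{B,\beta}(K)\le\exp(-\beta c)/c'$ for all admissible $b$.
\end{proof}

Let $\theta(p)$ be the probability that the origin lies in an infinite cluster of independent site percolation on $\Z^d$ with density $p$. The only fact we quote is the classical Peierls bound that $\theta(p)\to1$ as $p\to1$ when $d\ge2$ (see \cite[Chapter~1]{Gr}).

\begin{lem}\label{L:perc}
For every $\epsilon>0$ and $\eta\in(0,1)$ there are $\zeta>0$ and $\ell,\beta_1<\infty$ such that
\[
\E\,\nu(t_x>\zeta,\ x\leftrightarrow*)\ge\theta\big((1-\eta)^3\big)
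\]
for all $\beta>\beta_1$, $N\ge\ell$, $u\in\UU_a$ and $x\in\Lambda_N$.
\end{lem}

\begin{proof}
By Lemma~\ref{L:boxes}(b), choose an integer $\ell$ such that each box with all sides in $[\ell,2\ell)$ is good with probability greater than $1-\eta$. Up to translation there are finitely many such boxes. In a good box the heights are bounded away from zero on the compact set $\GG_B$. We may therefore choose $\zeta>0$ such that, for each of these boxes, the set
\[
K_B=\{\tau\in\Sp^B:\min_{y\in B}t_y\le\zeta\}
\]
is disjoint from $\GG_B$ with probability greater than $1-\eta$. Let $J_0=\min(4\zeta^2,2a\zeta)$.

Cut each coordinate interval of $\Lambda_N$ into intervals with lengths in $[\ell,2\ell)$. This partitions $\Lambda_N$ into a grid of boxes. Assign each edge of the enlarged graph to one box containing an endpoint of it. For each box $B$ of the grid, consider three events:
\begin{enumerate}
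\item[(i)] $q_\beta(B,K_B)\le\eta$;
\item[(ii)] either (i) fails, or $t_y>\zeta$ for all $y\in B$;
\item[(iii)] every edge assigned to $B$ whose coupling is at least $J_0$ is open.
\end{enumerate}
We use the joint law $\E\nu$ of $(\alpha,\tau,\omega)$. The events (i) are independent. By the second part of Lemma~\ref{L:laplace} and Fatou's lemma, each has probability at least $1-\eta$ when $\beta$ is large. Given $\alpha$ and the folded spins outside $B$, event (ii) has probability at least $1-\eta$, by the first part of that lemma. Given $\alpha$, $\tau$ and the edges not assigned to $B$, event (iii) fails with probability at most $2(2d+1)(2\ell)^d\exp(-\beta J_0)$, by \eqref{E:edge}. This is at most $\eta$ when $\beta$ is large. None of these conditions on $\beta$ involves $N$ or $u$.

Reveal the events one at a time: first all of type (i), then all of type (ii), then all of type (iii). Each has conditional probability at least $1-\eta$ given the earlier outcomes. Their indicators therefore dominate independent Bernoulli variables with mean $1-\eta$. So the boxes where all three events occur dominate site percolation with density $(1-\eta)^3$ on the grid.

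With probability at least $\theta((1-\eta)^3)$, a nearest-neighbor path of such boxes leads from the box of $x$ to a box meeting $\partial\Lambda_N$. All heights in these boxes exceed $\zeta$. Hence the edges inside them, the edges between consecutive ones, and the edges from the last one to $*$ have couplings at least $J_0$. By (iii) they are all open, and $x\leftrightarrow*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
Take $B_0$ and $\bar F$ from Lemma~\ref{L:boxes}(a). The closed set $K=\{\tau\in\Sp^{B_0}:F(\tau)\ge\bar F+\delta\}$ is disjoint from $\GG_{B_0}$. By Lemma~\ref{L:laplace} and bounded convergence, $\E q_\beta(B_0,K)\le\delta$ for all large $\beta$. Apply the first part of Lemma~\ref{L:laplace} in the box $z+B_0$, which lies in $\Lambda_N$ when $N$ is large. Since $F\le1$ and the law of the disorder is translation invariant,
\[
\E\,\nu\Big(\frac1{|Q|}\sum_{x\in z+Q}(1-t_x)\Big)\le\E\bar F+\delta+\E q_\beta(B_0,K)\le C\delta .
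\]
Next choose $\eta$ with $\theta((1-\eta)^3)\ge1-\delta$. For large $\beta$ and $N$, Lemma~\ref{L:perc} gives $\E\nu(x\not\leftrightarrow*)\le\delta$ for every $x\in\Lambda_N$. Both thresholds for $\beta$ are independent of $N$, $z$ and $u\in\UU_a$.

By \eqref{E:ES} and the bound $t_x\one\{x\leftrightarrow*\}\ge1-(1-t_x)-\one\{x\not\leftrightarrow*\}$,
\[
\liminf_{N\to\infty}\E\big[\langle M_z\cdot e_n\rangle_N^{\beta,u}\big]\ge\epsilon^d|Q|\,(1-C\delta).
\]
Since $\epsilon^d|Q|\ge(1-\epsilon)^d\ge1-d\delta$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Choose $\eta$ with $\theta((1-\eta)^3)\ge1/2$. By \eqref{E:ES} and Lemma~\ref{L:perc}, the claim holds with $c=\zeta/2$.
\end{proof}

\head{Conclusion.}
The proof treats the size of $\sigma_x\cdot e_n$ and its sign separately. The size is governed by a variational problem on a hemisphere. That problem has no domain walls, and a bound on the mean of one error field is enough to control it. For the sign one only needs minimizers to avoid the equator, and by the maximum principle one favorable patch of disorder ensures this throughout a box of any size. For these reasons no surgery on contours and no large deviation estimates for the field are needed, and the dimension enters only through the integrals $I_1,I_2$ and the percolation bound. The argument does not determine how the transition temperature depends on $\epsilon$.

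\end{document}
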